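\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\thm}[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof}\quad}
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\medskip\textbf{#1}\par\smallskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\sC}{\mathsf{C}}

\begin{document}

\title{\bf Mass gap in the two-phase region of the $\Phi^4_2$ quantum field and slow mixing for its stochastic quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We study the $\Phi^4_2$ quantum field at every value of the mass parameter below the critical point for spontaneous magnetization. We prove that the two pure phases are exponentially mixing, so that the corresponding quantum field theories have a mass gap. This was previously known only deep inside the two-phase region. We also prove that, in the whole region, the stochastic quantization on a torus of side $N$ has spectral gap at most $e^{-cN}$.

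\medskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 81T08, 60H15, 82B26, 60K35}

\smallskip
\noindent{\footnotesize{\bf Keywords}: stochastic quantization, pure phases, mass gap, random walk representation, random cluster representation}

\section{Introduction}

This paper is concerned with the equilibrium states of the stochastic quantization equation
\[
dX=(\Delta X-\mu X-\lambda\wick{X^3}+h)\,dt+\sqrt2\,dW(t),\qquad X(0)=x,\tag{1.1}
\]
on the plane and on the torus $\mathbb T^2_N$ of side $N$. Here $\lambda>0$ is fixed, $\mu$ and $h$ are real parameters and $W$ is a cylindrical Wiener process on $L^2$. Wick powers always refer to the covariance $(1-\Delta)^{-1}$ on the plane.

Parisi and Wu [PW81] proposed to obtain Euclidean quantum fields as long time limits of such equations. The field belonging to (1.1) is $\Phi^4_2$. On a rectangle $\Lambda$ it is
\[
\nu^\Lambda_h(d\phi)=c\exp\Big(-\int_\Lambda\big(\tfrac\lambda4\wick{\phi^4}+\tfrac{\mu-1}2\wick{\phi^2}-h\phi\big)dx\Big)\mathcal N^\Lambda(d\phi),
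\]
where $\mathcal N^\Lambda$ is the centered Gaussian measure with covariance $(1-\Delta)^{-1}$ and Dirichlet boundary conditions. The analogous measure on $\mathbb T^2_N$ with $h=0$ is denoted by $\nu^N$.

Solutions to (1.1) were constructed by Dirichlet forms in [AR91] and pathwise in [DD03, MW15], and the two notions were identified in [RZZ15]. On the torus, R\"ockner, Zhu and Zhu [RZZ16] proved that the $\Phi^4_2$ field is the only invariant measure and attracts every initial condition. By [TW18] the convergence is exponential, at a rate depending on $N$.

On the plane, ergodicity is tied to the phase structure. The stochastic quantization of a pure phase is ergodic [AKR97], and [RZZ16, Remark 1.3] points to the region where several phases coexist. Recent progress has been made on the other side of the transition. When the susceptibility is finite, the measures $\nu^N$ satisfy a uniform logarithmic Sobolev inequality [BD24] and (1.1) has a unique invariant measure on the plane [BDW25]. At weak coupling, stochastic quantization also yields exponential decay of correlations [DHYZ25, DG26]. Here we treat the two-phase region.

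We recall the definition of the phases from [GRS75, FS77, GlJ86]. For $h\ge0$ the moments of $\nu_h^\Lambda$ increase, as $\Lambda\uparrow\mathbb R^2$, to those of a Euclidean invariant and reflection positive measure $\nu_h$. As $h\downarrow0$ these decrease to the moments of a measure $\nu^+$ with the same two properties. Let $\nu^-$ be the image of $\nu^+$ under $\phi\mapsto-\phi$. For a set $B$ write $\phi(B)=\phi(1_B)$, and put
\[
m^*(\mu)=\int\phi([0,1)^2)\,d\nu^+,\qquad \mu_c=\sup\{\mu:m^*(\mu)>0\}.
\]
The function $m^*$ is nonincreasing, and $\mu_c$ is finite by [GJS74, GJS75]. Thus $\nu^+\ne\nu^-$ for $\mu<\mu_c$.

The basic question about such a state is whether it has a mass gap. This is known at weak coupling [GJS74], and more generally when the zero-field susceptibility is finite (see [MR76]). It is known for $h\ne0$, with a lower bound that vanishes as $h\to0$ [GRS75a]. In the two-phase region it is known for $-\mu$ sufficiently large, by the expansion of Glimm, Jaffe and Spencer [GJS76]. To our knowledge the rest of the two-phase region has remained open. For the Ising model on $\mathbb Z^d$, $d\geq3$, the corresponding problem was solved in [DGR20]. For the lattice $\phi^4$ model the supercritical random cluster representation is studied in [GPPS25, GKPPS26] at fixed lattice spacing. Our main result covers the whole two-phase region in the continuum.

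\thm{Theorem 1.1} Let $\lambda>0$ and $\mu<\mu_c$. There are $C,m_0>0$ such that for $\nu=\nu^+$, $\nu=\nu^-$ and $\nu=\nu_h$ with $0<h\le1$, and for all unit squares $Q,Q'$,
\[
0\le \mathrm{Cov}_\nu(\phi(Q),\phi(Q'))\le Ce^{-m_0\,\mathrm{dist}(Q,Q')}.
\]

\thm{Corollary 1.2} Let $\mu<\mu_c$. The Osterwalder--Schrader Hamiltonian of $\nu^\pm$ has a unique ground state and no spectrum in $(0,m_0)$.

\thm{Remark 1.3} i) We make no statement at $\mu=\mu_c$ and obtain no explicit value of $m_0$. We neither use nor prove that $\mu_c$ equals the threshold for finite susceptibility.

ii) Theorem 1.1 concerns mixing in space. It gives no rate of convergence in time for (1.1) in a pure phase.

\medskip
As a consequence of the estimates behind Theorem 1.1, the ergodicity proved in [RZZ16] is exponentially slow throughout the two-phase region.

\thm{Theorem 1.4} Let $\mu<\mu_c$ and $h=0$. There is $c>0$ such that for all large $N$
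\[
\nu^N\big(|\phi(\mathbb T^2_N)|<cN^2\big)\le e^{-cN},
\]
and the spectral gap of (1.1) in $L^2(\nu^N)$ is at most $e^{-cN}$.

\thm{Remark 1.5} Estimates of this kind were proved for $\Phi^4_3$ at sufficiently low temperature in [CGW22]. Our proof is restricted to two dimensions, because the constant $\kappa$ of Lemma 2.1 diverges with the cutoff in three dimensions.

\medskip
For the proof of Theorem 1.1 we take two independent copies $\phi,\phi'$ of the lattice approximation and set $t=(\phi+\phi')/\sqrt2$, $q=(\phi-\phi')/\sqrt2$. The covariance is the two-point function of $q$. We expand the two-point functions of $q$ and $t$ into random walks as in [BFS82]. The two weights of a path differ in a single sign. Their ratio is at most the probability that the infinite clusters of the two copies are not joined when the copies are coupled ferromagnetically along the path. Since the weights for $t$ have bounded total mass, it is enough to show that this probability is exponentially small.

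Two obstacles arise in the continuum limit. First, the path suppresses the field around it, so we need order under Dirichlet boundary conditions, uniformly in the lattice spacing. We obtain it from a correlation inequality (Lemma 3.1) and an induction on scales. Second, a piece of the path couples the two copies only if its local time is not too large, too small or too singular. We produce many such pieces by inserting loops.

Several ideas are borrowed. Counting contacts with the infinite cluster along an outer boundary goes back to [DGR20], where random currents and a multivalued map are used. Lemma 3.2 compares derivatives in the spirit of [AG91], and Lemma 3.4 uses the inequality of [Le77] much as it is used for the surface tension in [LP81]. The insertion of loops is a form of Kesten's pattern argument [Ke63].

Section 2 contains the lattice approximation and the two graphical representations. In Section 3 we establish order under Dirichlet boundary conditions. Theorem 1.1, Corollary 1.2 and Theorem 1.4 are proved in Section 4.

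\section{Preliminaries}

\subsection{Notations and some useful estimates}

Distances are taken in the maximum norm, $\Lambda_r=[-r,r]^2$, and $B^r$ is the $r$-neighborhood of a set $B$. We work on $\e\mathbb Z^2$ with $\e$ a negative power of $2$. Subsets of the plane are identified with their lattice points, and $\int dx=\e^2\sum_x$. We write $\bar\phi_B$ for the average of $\phi$ over $B$. Let $\Delta$ be the lattice Laplacian, $\Delta_\Omega$ its Dirichlet version and $G_\kappa$ the kernel of $(\kappa-\Delta)^{-1}$. Put
\[
c_\e=G_1(0),\qquad\mu_\e=\mu-3\lambda c_\e,\qquad \mathfrak l(x)=1+\log^+\frac1{|x|+\e}.
\]
For a finite set $\Omega$ and an external field $g$, let $\la\cdot\ra_{\Omega,\mu,g}$ be the expectation for the density
\[
Z^{-1}\exp\Big(-\int_\Omega\big(-\tfrac12\phi\Delta_\Omega\phi+\tfrac\lambda4\phi^4+\tfrac{\mu_\e}2\phi^2-g\phi\big)dx\Big).
\]
Indices are dropped when they are clear, and a semicolon denotes a covariance. This is a ferromagnet, and shrinking $\Omega$ amounts to setting some couplings to zero. An \emph{extra mass} $V\geq0$ means that $\mu$ is replaced by $\mu+V(x)$.

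We use two standard facts [GRS75, GRS76, GlJ86]. On a fixed rectangle or torus, the law, the moments and the Wick ordered partition function converge as $\e\to0$ to their continuum counterparts. The logarithm of this partition function on $\mathbb T_N^2$ is $O(N^2)$, locally uniformly in the parameters.

Throughout, $\mu$ stays in a fixed compact interval and $\e$ is taken small after all domains have been fixed. The constants $c,C>0$ may change from line to line. They do not depend on $\e$, on $h\in[0,1]$ or on the volume.

By [SG73], a lattice $\phi^4$ ferromagnet on any finite graph, with site dependent masses, is a limit with all moments of positive linear combinations of spins in ferromagnetic Ising models. The following classical inequalities therefore hold [GlJ86, Ne75].
\begin{itemize}
\item[(I1)] For $g\ge0$ the moments are nonnegative, increase with the couplings and with $g$, and decrease with the mass (Griffiths).
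\item[(I2)] If $|g'|\le g$, a moment in the field $g'$ is at most the same moment in the field $g$ (Ginibre).
\item[(I3)] For $g=0$ the moments are at most those of the centered Gaussian field with the same covariance (Lebowitz, Newman). For $g\ge0$ we have $\la\phi_x^3\ra\le3\la\phi_x^2\ra\la\phi_x\ra$ (GHS).
\item[(I4)] Increasing functions of $\phi$ are positively correlated (FKG).
\end{itemize}

\thm{Lemma 2.1} Let $0\le g\le1$, and allow an extra mass $V\ge0$. There is $\kappa\ge1$ such that the following hold.

(i) On every $\Omega$ and every large torus,
\[
\la\phi_x\ra\le C,\quad \la\phi_x^2\ra\le c_\e+C,\quad \mu_\e+3\lambda\la\phi_x^2\ra\le\kappa,\quad\la\phi_x\phi_y\ra\le C\,\mathfrak l(x-y).
\]

(ii) $\la\phi_x\ra\ge(\kappa+V-\Delta_\Omega)^{-1}g(x)$ and $\la\phi_x\phi_y\ra\ge(\kappa+V-\Delta_\Omega)^{-1}(x,y)$.

\smallskip\noindent Both statements remain true if $\kappa$ is increased.

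\pf (i) By (I1) it suffices to consider a large torus with $g=1$ and $V=0$. The logarithm of the Wick ordered partition function is convex in $\mu$, is $O(N^2)$, and has derivative $-\frac12N^2(\la\phi_x^2\ra-c_\e)$. This gives the second and third bounds.

Integration by parts and the Cauchy--Schwarz inequality show that the covariance operator dominates the inverse of the mean Hessian $-\Delta+\mu_\e+3\lambda\la\phi_x^2\ra$. Hence
\[
\la\phi_x\phi_y\ra-\la\phi_x\ra^2-(\kappa-\Delta)^{-1}(x,y)
\]
is a translation invariant positive definite kernel. Its diagonal is at most $C-\la\phi_x\ra^2$, which gives the other two bounds.

(ii) Integration by parts gives $(\mu_\e+V-\Delta_\Omega)\la\phi_x\ra+\lambda\la\phi_x^3\ra=g(x)$. By (I3) and (i) we get $(\kappa+V-\Delta_\Omega)\la\phi_x\ra\ge g(x)$, and the maximum principle applies. For the two-point function we may take $g=0$ by (I1) and argue in the same way.\eop

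\subsection{The random cluster representation}

Consider a ferromagnet on a finite graph with even single-site measures and couplings $J_{xy}\ge0$. A nonnegative field is represented by edges to a \emph{ghost} vertex $\mathfrak g$ with $|\phi_{\mathfrak g}|=1$. We allow two ghosts, and treat their signs like those of the other vertices.

Given $\phi$, open each edge independently with probability $1-\exp(-2J_{xy}(\phi_x\phi_y)^+)$. Let $\bP$ be the joint law of $|\phi|$ and the open edges. Conditionally on these, the clusters carry independent uniform signs. The \emph{mass} of a cluster $\sC$ in $B$ is $|\sC|_B=\int_{\sC\cap B}|\phi|\,dx$. For a set $U$ of vertices other than ghosts, let $\mathcal F_{U^c}$ be generated by $|\phi|$ outside $U$ and by the edges with no endpoint in $U$. The following facts are standard (cf. [GPPS25]).

\thm{Lemma 2.2} $\bP$ is positively associated. It increases stochastically when the couplings increase, or when a single-site measure is multiplied by an increasing function of $|\phi_x|$. The conditional law $\bP(\cdot\,|\mathcal F_{U^c})$ is positively associated and dominates the law for the ferromagnet restricted to $U$ and the ghosts.

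\pf Given $a=|\phi|$, the edges form the Ising random cluster model with couplings $J_{xy}a_xa_y$. It is positively associated and increases with the couplings and under wiring [Gr06, Chapter 3]. The density of $a$ with respect to the single-site measures is proportional to the Ising partition function $Z(a)$. By Griffiths' inequalities,
\[
\partial_{a_x}\log Z=\sum_yJ_{xy}a_y\la\sigma_x\sigma_y\ra
\]
increases with $a$, with the couplings and under wiring. Hence the law of $a$ satisfies the FKG lattice condition, and the densities to be compared have an increasing ratio. The conditional law is of the same form, with the outside vertices having fixed moduli and being wired according to the outside edges.\eop

Below the graph is $\Omega$ or $\Omega\times\{1,2\}$. For an integer $L$ and $v\in\mathbb Z^2$ put
\[
B_v=2Lv+[-L,L)^2,\qquad U_v=2Lv+\Lambda_{12L},\qquad \bP_v=\bP(\cdot\,|\mathcal F_{U_v^c}),
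\]
where $U_v$ includes both layers if there are two. An event \emph{lives on} $U_v$ if it depends only on the moduli in $U_v$ and the edges between vertices of $U_v$ or from $U_v$ to a ghost. Bounds on $\bP_v$ are meant almost surely.

\thm{Lemma 2.3} For every $\delta'>0$ there is $\delta>0$ with the following property. For $v$ in a finite set $\mathcal V\subset\mathbb Z^2$, let $A_v,H^1_v,H^2_v$ be increasing events living on $U_v$, with $\bP_v(A_v)\ge1-\delta$. Then on an extension of the probability space there are i.i.d. variables $\xi_v\in\{0,1\}$, $v\in\mathbb Z^2$, equal to $0$ with probability $\delta'$, such that:

(i) for $v\in\mathcal V$, $\xi_v=1$ implies $A_v$;

(ii) if $\Gamma\subset\mathcal V$ is a function of $\xi$ and $\bP_v(H_v^i)\ge y$ on $\Gamma$, then given $\xi$, at least $cy|\Gamma|$ of the events $H^i_v$, $v\in\Gamma$, occur with probability at least $1-e^{-cy|\Gamma|}$. Here $c$ is an absolute constant.

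\pf Let $\zeta_v^i$ be the indicator of $H_v^i$ multiplied by an independent Bernoulli variable with parameter $p$. Conditioning on all the $\zeta_u^i$ multiplies $\bP_v$ by
\[
\prod_{\zeta^i_u=1}1_{H^i_u}\prod_{\zeta^i_u=0}(1-p1_{H^i_u}).
\]
The number of factors that are not $\mathcal F_{U_v^c}$-measurable is bounded by an absolute constant. For small $p$ the second product therefore varies by a factor at most $2$. The first product is increasing. By positive association, $A_v$ fails with probability at most $2\delta$ given $\zeta$ and $\mathcal F_{U_v^c}$.

The events $A_u$ with $|u-v|>12$ are $\mathcal F_{U_v^c}$-measurable. By [LSS97], for small $\delta$ the indicators of the $A_v$ dominate, given $\zeta$, a product measure with density $1-\delta'$. This measure does not depend on $\zeta$, so $\xi$ can be taken independent of $\zeta$.

Finally, $\Gamma$ has a subset of size $c|\Gamma|$ with mutual distances greater than $12$. On it the $\zeta^i_v$ dominate independent Bernoulli variables with parameter $py$, which gives (ii).\eop

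We call $v$ \emph{good} if $\xi_v=1$ and \emph{bad} otherwise. Sites of $\mathbb Z^2$ are $*$-adjacent if their distance is $1$. Without the star, adjacency refers to nearest neighbors.

\subsection{The random walk representation}

Let $\gamma$ be the continuous time random walk with generator $\Delta$, and $E_x$ its expectation when started at $x$. Its occupation density is $\ell_T(y)=\e^{-2}\int_0^T1_{\gamma_s=y}\,ds$. The next formula is the integration by parts formula of [BFS82, BFS83], where the linear term has been included in the function that is differentiated.

\thm{Lemma 2.4} Let $\mathcal U$ be a smooth function on $[0,\infty)^\Omega$ which decays faster than exponentially, together with its derivatives. For $\ell\geq 0$ put
\[
[\Phi]_\ell=\int_{\mathbb R^\Omega}\Phi(t)\,\mathcal U(\tfrac12t^2+\ell)\exp\Big(\int_\Omega(\tfrac12t\Delta_\Omega t+gt)dx\Big)dt .
\]
If $\Phi$ is a polynomial with $L^2$-gradient $D\Phi$, and $\gamma$ is killed on leaving $\Omega$, then
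\[
[t_x\Phi]_\ell=\int_0^\infty E_x\big[D\Phi(\gamma_T)+g(\gamma_T)\Phi\big]_{\ell+\ell_T}\,dT .
\]

We also need to separate some regular loops from the walk.

\thm{Lemma 2.5} Let $L\ge2$. There is a measure $\mathfrak n$ on loops $\pi$ in $\Lambda_1$, with occupation densities $\ell_\pi$, such that the following hold.

(i) For the walk started at $0$ and stopped on leaving $\Lambda_L$, the exit point and the occupation density have the law of $(z,\ell^0+\sum_\pi\ell_\pi)$. Here $\ell^0\ge0$, and the sum runs over a Poisson process with intensity $\mathfrak n$ which is independent of $(z,\ell^0)$.

(ii) The total mass of $\mathfrak n$ lies in $[c,C]$, and $\int\ell_\pi(x)\,\mathfrak n(d\pi)\le C$ for all $x$.

(iii) For $\mathfrak n$-almost every $\pi$,
\[
T_\pi:=\int\ell_\pi\in[1,2],\qquad\int\ell_\pi^2\le2c_\e T_\pi+C,\qquad\sup_y\int\ell_\pi(x)\,\mathfrak l(x-y)^2dx\le C .
\]

\pf Let $\mathfrak m=\sum_x\int_0^\infty T^{-1}P_x(\,\cdot\,;\gamma_T=x)\,dT$ be the loop measure. Given the loop erasure $\eta$ of the stopped walk, its occupation density has the law of that of a Poisson process with intensity $\mathfrak m$, restricted to the loops in $\Lambda_L$ that meet $\eta$ [LJ11, Chapter 8].

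Let $\mathfrak n$ be the restriction of $\mathfrak m$ to the loops that stay in $\Lambda_1$, wind around the origin and satisfy (iii). Each of them meets $\eta$, whatever $\eta$ is. This proves (i). Let $p_s$ be the heat kernel. Then $\int\ell_\pi(x)\mathfrak n(d\pi)\le\int_1^2p_T(0)dT$, which gives the upper bounds in (ii).

By the invariance principle, the loops with $T_\pi\in[1,2]$ that stay in $\Lambda_1$ and wind around the origin have measure at least $c$. It remains to check that, for a bridge of duration $T\in[1,2]$, the last two bounds in (iii) hold with probability close to one if $C$ is large.

The variable $\mathcal I=\iint\ell_\pi(x)\ell_\pi(y)(|x-y|+\e)^{-1}$ has bounded mean. A square of radius $r$ has $\ell_\pi$-mass at most $((2r+\e)\mathcal I)^{1/2}$. This gives the last bound.

For the middle bound we follow Varadhan's argument. For the free walk let $I_T=\int\ell_T^2$. Then $EI_T\le2T\int_0^Tp_s(0)ds\le2c_\e T+C$. Moreover $I_{2T}=I_T+I_T'+2J$, where $I_T'$ is an independent copy of $I_T$ and $J$ is the intersection local time of two independent walks. We have $EJ^2\le4\|\int_0^Tp_sds\|_{L^2}^4\le CT^2$. Hence
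\[
(\mathrm{Var}\,I_{2T})^{1/2}\le\sqrt2\,(\mathrm{Var}\,I_T)^{1/2}+CT .
\]
Since $I_T\le T$ for $T\le\e^2$, it follows that $\mathrm{Var}\,I_T\le CT^2$. Each half of the bridge has a bounded density with respect to the free walk, and the intersection local time of the two halves has bounded mean. The claim follows.\eop

\section{The necessary estimates in the two-phase region}

We first show that lowering the mass is at least as effective as adding a ferromagnetic interaction of finite range. This rests on the following inequality. The constant $3$ in its first term is essential, since it has to cancel the Wick counterterm.

\thm{Lemma 3.1} Let $|g'|\le g$, and let $\phi,\phi'$ be independent, with external fields $g$ and $g'$. Put
\[
F(x,y)=\la(\phi_x+\phi'_x)(\phi_y-\phi'_y)\ra,\qquad F_3(x,y)=\la(\phi_x+\phi'_x)(\phi_y^3-\phi_y'^3)\ra .
\]
Then $F\ge0$ and
\[
F_3(x,y)\le3\la\phi_y^2\ra_gF(x,y)+3\la\phi_x\phi_y\ra_gF(y,y).\tag{3.1}
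\]

\pf For an Ising ferromagnet and an odd set $J$ put $F(x,J)=\la(\sigma_x+\sigma'_x)(\sigma_J-\sigma'_J)\ra$. By [SG73] and multilinearity it suffices to prove $F(x,y)\ge0$ and
\[
F(x,y_1y_2y_3)\le\frac12\sum_{(i,j,k)}\Big(F(x,y_i)\la\sigma_{y_j}\sigma_{y_k}\ra_g+F(y_j,y_i)\la\sigma_x\sigma_{y_k}\ra_g\Big),\tag{3.2}
\]
where the sum is over the six permutations. We may assume that the four vertices are distinct, by attaching new vertices to them with couplings tending to infinity.

Add two vertices $a,b$, coupled to the others by $(g+g')/2$ and $(g-g')/2$. Write $\la\cdot\ra^0$ for the zero-field state on the enlarged graph, and $s=\la\sigma_a\sigma_b\ra^0$. The fields $g$ and $g'$ correspond to conditioning on $(\sigma_a,\sigma_b)=(1,1)$ and $(1,-1)$. Expanding these conditions gives
\[
\frac{1-s^2}2F(x,J)=\la\sigma_x\sigma_J\sigma_a\sigma_b\ra^0-\la\sigma_x\sigma_J\ra^0\la\sigma_a\sigma_b\ra^0+\la\sigma_x\sigma_a\ra^0\la\sigma_J\sigma_b\ra^0-\la\sigma_x\sigma_b\ra^0\la\sigma_J\sigma_a\ra^0 .
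\]

We use random currents and the switching lemma [Ai82]. Let $\mathbb W$ be the weight of two independent currents, with sources $\{x,a,b\}\cup J$ and $\emptyset$, multiplied by $4(1-s^2)^{-1}Z^{-2}$. Connections refer to the sum of the currents, and $\sC_a,\sC_b$ are the clusters of $a,b$. By switching, the four terms above become the indicators
\[
1-1_{a\leftrightarrow b}+1_{x\leftrightarrow a}-1_{x\leftrightarrow b}.
\]
This expression vanishes when $a\leftrightarrow b$. From now on we restrict $\mathbb W$ to $a\not\leftrightarrow b$. Then
\[
F(x,J)=\mathbb W(x\in\sC_a)+\tfrac12\mathbb W(x\notin\sC_a\cup\sC_b).
\]
Each of $\sC_a,\sC_b$ contains an odd number of the vertices in $\{x\}\cup J$. For $J=\{y\}$ this gives $F(x,y)=\mathbb W(x\in\sC_a,y\in\sC_b)\ge0$. For $J=\{y_1,y_2,y_3\}$ it gives
\[
F(x,J)=\mathbb W(E_0)+\tfrac12\sum_{(i,j,k)}\mathbb W(E_{ijk}).
\]
Here $E_0$ is the event that $x$ is the only one of the four vertices in $\sC_a$. The event $E_{ijk}$ says that $y_i$ is the only one in $\sC_b$ and that $y_j\in\sC_a$.

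On $E_0$ we sum over $\sC_a$. The currents outside $\sC_a$ produce the factor $\la\sigma_b\sigma_{y_1}\sigma_{y_2}\sigma_{y_3}\ra^0$ of the graph with $\sC_a$ removed. By the inequalities of Lebowitz and Griffiths this is at most $\frac12\sum_{(i,j,k)}\la\sigma_b\sigma_{y_i}\ra^0\la\sigma_{y_j}\sigma_{y_k}\ra_g$, with the first factor still taken in that graph. Summing this first factor over $\sC_a$ gives at most $F(x,y_i)$.

On $E_{ijk}$ we sum over $\sC_b$. Switching in the graph with $\sC_b$ removed produces the factor $\la\sigma_a\sigma_{y_j}\ra^0\la\sigma_x\sigma_{y_k}\ra^0$ of that graph. The second factor is at most $\la\sigma_x\sigma_{y_k}\ra_g$. Summing the first over $\sC_b$ gives at most $F(y_j,y_i)$. This proves (3.2).\eop

\thm{Lemma 3.2} Let $r\ge1$ and $D^{r+1}\subset\Omega$. Write $\iint_r$ for the integral over $x,y\in D$ with $|x-y|\le r$.

(i) If $Z_h$ is the partition function in the constant field $h\in[0,1]$, then
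\[
\iint_r\big(\la\phi_x\phi_y\ra_h-\la\phi_x\phi_y\ra_0\big)\le-C_r\,\partial_\mu\log(Z_h/Z_0).
\]

(ii) In zero field, let $f,f'\ge0$, $u(x)=\la\phi_x\phi(f)\ra$ and $u'(x)=\la\phi_x\phi(f')\ra$. Then
\[
\iint_r|u(x)u'(y)-u(y)u'(x)|\le-C_r\,\partial_\mu\la\phi(f)\phi(f')\ra .
\]

\pf Let $|g'|\le g\le1$. We integrate by parts in $\phi_y$ and in $\phi'_y$. The contact terms cancel, and by (I2)
\[
(\mu_\e-\Delta_y)F(x,y)+\lambda F_3(x,y)=(g-g')(y)\la\phi_x+\phi'_x\ra\ge0 .
\]
By (3.1) and Lemma 2.1,
\[
(\kappa-\Delta_y)F(x,y)\ge-C\,\mathfrak l(x-y)F(y,y).
\]
Fix $x\in D$ and run the walk from $x$ until time $1$, killed on leaving $x+\Lambda_{r+1}$. Its density at time $1$ is at least $c_r$ on $x+\Lambda_r$, and its Green function is at most $C\mathfrak l$. Since $F\ge0$, Dynkin's formula gives
\[
c_r\int_{|y-x|\le r}F(x,y)dy\le F(x,x)+C\int_{|y-x|\le r+1}\mathfrak l(x-y)^2F(y,y)dy .
\]
Integrating over $x$ we obtain
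\[
\iint_rF(x,y)\le C_r\int_\Omega F(y,y)dy=C_r\int_\Omega\big(\la\phi_y^2\ra_g-\la\phi_y^2\ra_{g'}\big)dy.\tag{3.3}
\]

Since $F(x,y)+F(y,x)=2(\la\phi_x\phi_y\ra_g-\la\phi_x\phi_y\ra_{g'})$, the choice $g=h$, $g'=0$ gives (i).

For (ii) take $g=s(f+f')$ and $g'=s(f-f')$. As $s\to0$,
\begin{align*}
F(x,y)-F(y,x)&=4s^2\big(u(x)u'(y)-u(y)u'(x)\big)+O(s^4),\\
F(y,y)&=2s^2\la\phi_y^2;\phi(f)\phi(f')\ra+O(s^4).
\end{align*}
Now use (3.3) and $|F(x,y)-F(y,x)|\le F(x,y)+F(y,x)$.\eop

For an integer $k$, a \emph{$k$-block} is a translate of $[0,k)^2$. We say that $\mathcal H(k,r,\mu,a)$ holds if, for a $k$-block $B$ and all small $\e$,
\[
\la\bar\phi_B^2\ra_{B^r,\mu,0}\ge a .
\]
By (I1) this persists when $r$ increases or $\mu$ decreases.

\thm{Lemma 3.3} Let $\mu_2<\mu_1<\mu_c$. For every $k$ there is $r$ such that $\mathcal H(k,r,\mu_2,m^*(\mu_1)^2/2)$ holds.

\pf Take $\Omega=\Lambda_N$, and let $B$ run over the $k$-blocks of a tiling that are at distance at least $k+1$ from the boundary. We integrate Lemma 3.2(i), with $r=k$, over $[\mu_2,\mu_1]$. By Lemma 2.1 we have $0\le\log(Z_h/Z_0)\le ChN^2$. Using (I1) we get
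\[
(\mu_1-\mu_2)\sum_B\Big(\la\bar\phi_B\ra_{\mu_1,h}^2-\la\bar\phi_B^2\ra_{\mu_2,0}\Big)\le C_khN^2 .
\]
Let $\e\to0$, divide by $N^2$, and let $N\to\infty$ and then $h\downarrow0$. This shows that $\int\bar\phi_B^2\,d\nu_0\ge m^*(\mu_1)^2$ at $\mu=\mu_2$. The claim follows because $\nu_0$ is the limit of the Dirichlet measures.\eop

Lemma 3.3 gives no control on $r$ in terms of $k$. The next lemma allows us to double $k$ at a small cost.

\thm{Lemma 3.4} Let $k\ge3$, $0<\theta\le1$ and $a\ge a_0>0$, and assume $\mathcal H(k,r,\mu,a)$. Let $D$ be a rectangle made of at most $100$ $k$-blocks, and let $\Omega\supset D^{r+k}$. Then there is $\mu'\in[\mu-\theta,\mu]$ such that $\Sigma(B,B')=\la\bar\phi_B\bar\phi_{B'}\ra_{\Omega,\mu',0}$ satisfies
\[
\Sigma(B,B)\Sigma(B',B')-\Sigma(B,B')^2\le\frac{C}{k\theta}\tag{3.4}
\]
for all blocks $B,B'$ of $D$. The constant depends on $a_0$ but not on $k,r,\theta$.

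\pf Put $u'(x)=k^{-2}\la\phi_x\phi(D^k)\ra_\Omega$ and $u_B(x)=\la\phi_x\bar\phi_B\ra_\Omega$. Both are at most $C$ by Lemma 2.1.

Let $x\in D$ and $y\in B$. The block $B+x-y$ is contained in $D^k$, and its $r$-neighborhood is contained in $\Omega$. By (I1), $u'(x)\ge\la\phi_y\bar\phi_B\ra_{B^r,\mu,0}$ for all masses below $\mu$. Averaging over $y$ gives $u'\ge a_0$ on $D$.

The quantities $k^{-2}\la\bar\phi_B\phi(D^k)\ra$ are bounded. Hence Lemma 3.2(ii), integrated over $[\mu-\theta,\mu]$, gives a value $\mu'$ at which
\[
\sum_B\iint_2\Big|\frac{u_B}{u'}(x)-\frac{u_B}{u'}(y)\Big|\le\frac C\theta .
\]
Let $\alpha_B\in[0,C]$ be the average of $u_B/u'$ over $D$. Chaining along adjacent unit squares gives the Poincar\'e inequality $\int_D|u_B/u'-\alpha_B|\le Ck/\theta$. Therefore
\[
\Sigma(B,B')=\alpha_B\,k^{-2}\int_{B'}u'+O\Big(\frac1{k\theta}\Big).
\]
Thus $\Sigma$ is within $C/(k\theta)$ of a bounded matrix of rank one, and (3.4) follows.\eop

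\thm{Theorem 3.5} Let $\mu<\mu_c$ and $\delta>0$. There is an integer $L\ge2$ such that, for the zero-field system on $\Lambda_{5L}$ and all small $\e$, the annulus $\{3L\le|x|\le4L\}$ contains an open circuit around the origin with probability at least $1-\delta$.

\pf \textbf{Step 1} Choose $\mu<\mu_3<\mu_2<\mu_1<\mu_c$ and put $a_0=m^*(\mu_1)^2/4$. We prove that $\mathcal H(k,2k,\mu_3,a_0)$ holds for arbitrarily large $k$.

Apply Lemma 3.4 with $D$ a $2k$-block and $\theta=k^{-1/2}$. Since $\Sigma(B,B)\ge a$ and $\Sigma\geq0$, (3.4) gives $\Sigma(B,B')\ge a-Ck^{-1/2}$. So for $a\ge a_0$ and $\tilde\mu\in[\mu_3,\mu_2]$,
\[
\mathcal H(k,r,\tilde\mu,a)\ \Longrightarrow\ \mathcal H(2k,\ r+k,\ \tilde\mu-k^{-1/2},\ a-Ck^{-1/2}).
\]
The losses are summable along $k=2^jk_0$. We start from $\mathcal H(k_0,r_0,\mu_2,2a_0)$, given by Lemma 3.3, with $k_0$ so large that the total losses are below $\mu_2-\mu_3$ and $a_0$. Then $\mathcal H(k,r_0+k,\mu_3,a_0)$ holds for all $k=2^jk_0$, which proves the claim.

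\textbf{Step 2} For such a $k$ let $L=10k$ and
\[
\Omega=[-L,9L]\times[0,L],\qquad D=[-5k,8L+5k)\times[4k,5k).
\]
Let $B,B'$ be the first and the last block of $D$. Lemma 3.4 with $\theta=\min(1,\mu_3-\mu)$ gives $\mu'\in[\mu,\mu_3]$ and $\alpha\in\mathbb R$ with $\la(\bar\phi_B-\alpha\bar\phi_{B'})^2\ra_{\Omega,\mu',0}\le C/k$.

Let $E$ be the event that $[0,8L]\times[0,L]$ has no open crossing from left to right. On $E$ no cluster meets both $B$ and $B'$. Averaging over the signs of the clusters,
\[
\la(\bar\phi_B-\alpha\bar\phi_{B'})^2\ra\ge k^{-4}\,\mathbf E\Big[1_E\sum_{\sC}|\sC|_B^2\Big].
\]
The sum over clusters is an increasing function, and $E$ is measurable outside $B^{2k}$. By Lemma 2.2 and Step 1 the right hand side is at least $a_0\bP(E)$. Hence $\bP(E)\le C/k$ at $\mu'$, and also at $\mu$ by Lemma 2.2. Four such crossings produce the circuit, so it suffices to take $k$ large.\eop

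Let $A_v$ be the event that the translate by $2Lv$ of the annulus in Theorem 3.5 contains an open circuit around $2Lv$. If there are two layers, we require this in each of them. The circuits of $*$-adjacent sites intersect, because their interiors overlap and neither contains the other.

We end this section with three local estimates, in which $L$ is fixed. For $\ell\ge0$ let $\la\cdot\ra_{\ell,\pm}$ be the law of two independent copies $\phi,\phi'$, reweighted by
\[
\exp\Big(-\lambda\int\ell\,(\phi^2+\phi'^2\mp\phi\phi')dx\Big).\tag{3.5}
\]
The system $\la\cdot\ra_{\ell,+}$ is a ferromagnet on $\Omega\times\{1,2\}$. It has extra mass $2\lambda\ell$, and \emph{rungs} with coupling $\lambda\e^2\ell(x)$ join the two layers.

\thm{Lemma 3.6} Let $\Omega=U_0$ and $B=B_0$.

(i) For every $M$ there is $y>0$ with the following property. Suppose that $\int_\Omega\ell\le M$ and $\ell\ge\ell_\pi$, where $\pi\subset\Lambda_{10L}$ is a translate of a loop satisfying Lemma 2.5(iii). Then, in the zero-field system $\la\cdot\ra_{\ell,+}$, the set $B\times\{1\}$ is connected to $B\times\{2\}$ with probability at least $y$.

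(ii) In one layer with field $h1_{\Omega\setminus\Lambda_{5L}}$, the set $B$ is connected to the ghost with probability at least $ch^2$.

(iii) In one layer with zero field, with probability at least $c$ the clusters that leave $\Lambda_{5L}$ have total mass at least $c$ in $B$.

\pf (i) By Lemma 2.2 we may keep the extra mass and replace the rungs by $s\e^2\ell_\pi$ with $s\le\lambda$. Denote the resulting state by $\la\cdot\ra^s$, and put $S=\phi(B)\phi'(B)$ and $Y=\int\ell_\pi\phi\phi'$.

By (I3) the moments of $Y$ under $\la\cdot\ra^0$ are at most those for two independent Gaussian fields. Hence $\la e^{2sY}\ra^0\le\det(1-4s^2\mathcal K^2)^{-1/2}$, where $\mathcal K$ has kernel $\ell_\pi(x)^{1/2}\la\phi_x\phi_y\ra^0\ell_\pi(y)^{1/2}$. By Lemmas 2.1 and 2.5(iii), $\mathrm{Tr}\,\mathcal K^2\le C$. So we can fix $s\ge c$ with $\la e^{2sY}\ra^0\le2$. Then $\la S^2\ra^s\le C$. Since all terms in the expansion of $e^{sY}$ contribute nonnegatively,
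\[
\la S\ra^s\ge\frac s2\la SY\ra^0=\frac s2\int\ell_\pi u^2,\qquad u(x)=\la\phi_x\phi(B)\ra^0 .
\]

Let $u_0=(\kappa-\Delta_\Omega)^{-1}1_B$, so that $u_0\le1$ everywhere and $u_0\ge c$ on $\Lambda_{10L}$. By Lemma 2.1(ii), $u\ge(\kappa+2\lambda\ell-\Delta_\Omega)^{-1}1_B$. The Feynman--Kac formula and Jensen's inequality give, on $\Lambda_{10L}$,
\[
u(x)\ge c\exp\Big(-C\int_\Omega G_\kappa(x-y)\ell(y)dy\Big).
\]
By Lemma 2.5(iii), $\iint\ell_\pi(x)G_\kappa(x-y)\ell(y)\le CM$. A second use of Jensen's inequality gives $\int\ell_\pi u^2\ge ce^{-CM}$.

If the two sets are not connected, the conditional mean of $S$ given the clusters is zero. So the probability of a connection is at least $(\la S\ra^s)^2/\la S^2\ra^s$, which proves (i).

(ii) In the same way the probability is at least $\la\phi(B)\ra^2/\la\phi(B)^2\ra$, and Lemma 2.1 applies.

(iii) Let $B'=B_{(4,0)}$, and let $\Theta$ be the total mass in question. The conditional mean of $\phi(B)\phi(B')$ given the clusters is $\sum_\sC|\sC|_B|\sC|_{B'}$, which is at most $\Theta(\sum_\sC|\sC|_{B'}^2)^{1/2}$. By Lemma 2.1 and (I3), for every $\theta>0$,
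\[
c\le\la\phi(B)\phi(B')\ra\le C\theta+C\,\bP(\Theta\ge\theta)^{1/2}.
\]
Now take $\theta$ small.\eop

\section{The mass gap and slow mixing}

Fix $\mu<\mu_c$. Let $\delta'$ be a small absolute constant, as required by the Peierls estimates below, and take $\delta$ from Lemma 2.3. Fix $L$ as in Theorem 3.5 with $\delta/2$ in place of $\delta$. From now on constants may depend on $L$.

\medskip\noindent\emph{Proof of Theorem 1.1.} Let $0<h\le1$, $Q=[0,1)^2$, and let $Q'$ be a unit square outside $\Lambda_{n+2L}$, where $n$ is large. Let $\Omega=\Lambda_N$, with $N$ large depending on $h$ and $Q'$. We shall prove that for small $\e$
\[
\la\phi(Q);\phi(Q')\ra_{\Omega,\mu,h}\le Ce^{-cn},\tag{4.1}
\]
with constants independent of $h$. The theorem then follows from (I4), Lemma 2.1 and translation invariance by letting $\e\to0$, $N\to\infty$ and, for $\nu^\pm$, $h\downarrow0$.

\step{Comparison of two random walk expansions}

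Let $\phi,\phi'$ be independent copies, $t=(\phi+\phi')/\sqrt2$ and $q=(\phi-\phi')/\sqrt2$. The left hand side of (4.1) equals $\la q(Q)q(Q')\ra$. The external field is $\sqrt2h$ for $t$ and zero for $q$, and the potential is
\[
\frac\lambda8(t^4+6t^2q^2+q^4)+\frac{\mu_\e}2(t^2+q^2).
\]
Replacing $t^2$ by $t^2+2\ell$ adds $\lambda\ell(\phi^2+\phi'^2-\phi\phi')+\frac\lambda2\ell^2+\mu_\e\ell$ to it. Replacing $q^2$ by $q^2+2\ell$ adds the same expression with $+\phi\phi'$. The weights of a path in Lemma 2.4, for $t$ and for $q$, are therefore
\[
W_\pm(\ell)=\Big\la\exp\Big(-\int\big[\lambda\ell(\phi^2+\phi'^2\mp\phi\phi')+\tfrac\lambda2\ell^2+\mu_\e\ell\big]dx\Big)\Big\ra .
\]
Put $R(\ell)=W_-(\ell)/W_+(\ell)$.

For a walk started at $x_0\in Q$, let $x_{j+1}$ be its exit point from $x_j+\Lambda_L$. We call the part of the walk from $x_j$ to $x_{j+1}$ the $j$-th \emph{piece}. We stop at the first $x_J$ outside $\Lambda_n$, reached at time $\tau$, and call $(x_0,\dots,x_J)$ the \emph{skeleton}. The walk does not visit $Q'$ before $\tau$. By Lemma 2.4 and the strong Markov property,
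\[
\la q(Q)q(Q')\ra=\int_QE_x\Big[W_-(\ell_\tau)\la q_{x_J}q(Q')\ra_{\ell_\tau,-}\Big]dx .
\]
The map $\phi'\mapsto-\phi'$ exchanges $q$ and $t$. It turns $\la\cdot\ra_{\ell,-}$ into the ferromagnet $\la\cdot\ra_{\ell,+}$ with fields $h$ and $-h$ in the two layers. By (I2),
\[
\la q_yq(Q')\ra_{\ell,-}\le\la t_yt(Q')\ra_{\ell,+}.
\]

Next we apply Lemma 2.4 to $t$. This gives a positive measure $\varrho_y$ on occupation densities, independent of $\ell$ and of the potential, such that
\[
W_+(\ell)\la t_yt(Q')\ra_{\ell,+}=\int W_+(\ell+\ell')\,\varrho_y(d\ell').
\]
It describes either one walk from $y$ to $Q'$, or two walks started at $y$ and in $Q'$, each ending with the weight $\sqrt2h$.

Define the positive measure
\[
\bM=W_+(\ell)\,\varrho_{x_J}(d\ell')\,P_x(d\gamma)\,1_Q(x)dx,\qquad \ell:=\ell_\tau+\ell'.
\]
It is the part of the expansion of $\la t(Q)t(Q')\ra$ in which the first walk lasts beyond $\tau$. We have shown that
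\[
\la q(Q)q(Q')\ra\le\bM[R(\ell_\tau)],\qquad\bM[1]\le\la t(Q)t(Q')\ra\le C.\tag{4.2}
\]
Everything below depends only on the skeleton and the occupation densities. We may therefore represent each piece as in Lemma 2.5(i), and speak of the \emph{loops of a piece}.

\step{An upper bound on the occupation density}

Put $w(x)=\la\phi_x^2\ra_{\ell,+}-c_\e$, and define the \emph{load} of a set $S$ by
\[
\mathcal L(S)=\int_{S\cap\Omega}(\ell+w^+)\,dx .
\]
Let $S$ be a union of $m\geq1$ squares $U_v$, and let $g=e^{-\mathrm{dist}(\cdot,S)}$, so that $\int g\le Cm$. We repeat the expansion of $\la t(Q)t(Q')\ra$ with the additional factor $\Psi=\exp(\frac12\int g(t^2+q^2))$ in the potential. Since $t^2+q^2=\phi^2+\phi'^2$, this gives
\[
\bM\Big[e^{\int g\ell}\la\Psi\ra_{\ell,+}\Big]\le\la t(Q)t(Q')\Psi\ra\le C\exp\Big((c_\e+C)\int g\Big).
\]
In the last step we used (I1) and Lemma 2.1 at mass $\mu-1$. By Jensen's inequality,
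\[
\bM\Big[\exp\int g(\ell+w)\Big]\le e^{Cm}.
\]

To bound $w$ from below we remove the rungs by (I1), and then use Lemma 2.1(ii) and the resolvent identity:
\begin{align*}
w(x)&\ge(\kappa+2\lambda\ell-\Delta_\Omega)^{-1}(x,x)-c_\e\\
&\ge-C_\kappa\,\mathfrak l(\mathrm{dist}(x,\Omega^c))-2\lambda\int G_\kappa(x-y)^2\ell(y)dy .
\end{align*}
Choose $\kappa$ so large that $2\lambda\int G_\kappa(x)^2e^{|x|}dx\le\frac12$. Then $\int gw^-\le Cm+\frac12\int g\ell$, and hence
\[
\bM\big[e^{\mathcal L(S)/2}\big]\le e^{Cm}.\tag{4.3}
\]

Call $\Gamma\subset\mathbb Z^2$ \emph{admissible} if it is $*$-connected, $|\Gamma|\ge n/(2L)$ and $\mathrm{dist}(0,\Gamma)\le|\Gamma|$. There are at most $C_0^m$ admissible sets with $m$ sites, for an absolute constant $C_0$. By (4.3) there is $M$ such that, outside a set of $\bM$-measure $Ce^{-cn}$,
\[
\mathcal L\Big(\bigcup_{v\in\Gamma}U_v\Big)\le M|\Gamma|\quad\text{for all admissible }\Gamma.\tag{4.4}
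\]

\step{Estimate of $R(\ell_\tau)$}

Fix the walk up to time $\tau$. Let $\bP$ be the random cluster measure of $\la\cdot\ra_{\ell_\tau,+}$, with the field in layer $i$ represented by a ghost $\mathfrak g_i$. Now $R(\ell_\tau)$ is the ratio of the partition functions with opposite and with equal ghost signs. So if $s=\bP(\mathfrak g_1\leftrightarrow\mathfrak g_2)$, then
\[
R(\ell_\tau)=\frac{1-s}{1+s}\le\bP(\mathfrak g_1\not\leftrightarrow\mathfrak g_2).
\]

Let $K$ be the set of $v\in\mathbb Z^2$ with $|2Lv-x_j|\le7L$ for some $j<J$. It is connected, contains $0$ and has diameter at least $n/(2L)$. Let $\mathcal V$ be the set of $v\notin K$ with $U_v\subset\Omega$. For $v\in\mathcal V$ the density $\ell_\tau$ vanishes on $2Lv+\Lambda_{5L}$. Hence $\bP_v(A_v)\ge1-\delta$ by Lemma 2.2 and Theorem 3.5. We apply Lemma 2.3 with the following events.
\begin{itemize}
\item $H_v^1$: the sets $B_v\times\{1\}$ and $B_v\times\{2\}$ are connected inside $U_v$, without using ghost edges.
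\item $H_v^2$: for $i=1,2$, the set $B_v\times\{i\}$ is connected to $\mathfrak g_i$ inside layer $i$ of $U_v$, without using ghost edges in $2Lv+\Lambda_{5L}$.
\end{itemize}
In both cases the connecting paths must cross the circuits of $A_v$ in both layers. Consequently $\mathfrak g_1\leftrightarrow\mathfrak g_2$ as soon as a $*$-connected set of good sites of $\mathcal V$ contains a site with $H^1_v$ and a site with $H^2_v$.

Let $\mathcal E$ be the event that all clusters of bad sites are finite, and that in every admissible set fewer than half of the sites are bad or adjacent to a bad site. It depends on $\xi$ only. As $\delta'$ is small, counting admissible sets gives $P(\mathcal E^c)\le Ce^{-cn}$.

Let $\xi\in\mathcal E$, and let $\hat K$ be the component of $K\cup\{\text{bad sites}\}$ containing $K$. Let $\Gamma$ be the set of sites adjacent to $\hat K$ that are connected to infinity in the complement of $\hat K$. This set is $*$-connected [Ti13] and surrounds $K$, so it is admissible. It depends only on $\xi$ and the skeleton. Its sites are good, lie outside $K$, and are adjacent to $K$ or to a bad site. By the definition of $\mathcal E$,
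\[
\text{at least half of the sites of $\Gamma$ are adjacent to $K$.}\tag{4.5}
\]
In particular $|\Gamma|\le Cn^2$, and $\Gamma\subset\mathcal V$ for large $N$.

Moreover, $\Gamma$ is $*$-connected to infinity through good sites outside $K$. Otherwise the outer boundary of its cluster would be an admissible set of bad sites. So $\Gamma$ is $*$-connected within $\mathcal V$ to at least $cN$ good sites $v$ such that $\ell_\tau=0$ on $U_v$. At these sites $\bP_v(H_v^2)\ge ch^4$, by Lemmas 2.2 and 3.6(ii). For large $N$, one of these events occurs with conditional probability at least $1-e^{-n}$.

For $y>0$ let $n_y$ be the number of $v\in\Gamma$ with $\bP_v(H_v^1)\ge y$. Lemma 2.3(ii) now gives
\[
R(\ell_\tau)\le Ce^{-cn}+E_\xi\big[1_{\mathcal E}\,e^{-cyn_y}\big].\tag{4.6}
\]
The law of $\xi$ does not depend on the walk.

\step{Insertion of loops}

Fix $\xi\in\mathcal E$ and the skeleton. By (4.5) we can select a set $\Gamma'\subset\Gamma$ of $k\ge c|\Gamma|$ sites adjacent to $K$, with mutual distances greater than $12$. For $v\in\Gamma'$ we select a piece $j(v)$ with $|2Lv-x_{j(v)}|\le9L$. The squares $U_v$, $v\in\Gamma'$, are disjoint, and the loops of the piece $j(v)$ lie in $2Lv+\Lambda_{10L}$. Call $v$ \emph{empty} if this piece has no loop. On the event (4.4),
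\[
\sum_{v\in\Gamma'}\mathcal L(U_v)\le M_1k\tag{4.7}
\]
for a constant $M_1$.

We estimate the effect of adding one loop $\pi_v$ to each piece $j(v)$, for $v$ in a set $I'\subset\Gamma'$. This changes neither the skeleton nor $\varrho_{x_J}$. The loops are disjoint, and $\la\phi_x\phi'_x\ra_{\ell,+}\ge0$. Jensen's inequality for $\la\cdot\ra_{\ell,+}$ therefore gives
\begin{align*}
\frac{W_+(\ell+\sum_{v\in I'}\ell_{\pi_v})}{W_+(\ell)}
&\ge\prod_{v\in I'}\exp\Big(-\int\big[2\lambda\ell_{\pi_v}(c_\e+w)+\lambda\ell\,\ell_{\pi_v}+\tfrac\lambda2\ell_{\pi_v}^2+\mu_\e\ell_{\pi_v}\big]\Big)\\
&\ge\prod_{v\in I'}\exp\Big(-C-2\lambda\int\ell_{\pi_v}(\ell+w^+)\Big).
\end{align*}
In the second line we used Lemma 2.5(iii). The divergent terms cancel, since their sum is $(2\lambda+\lambda-3\lambda)c_\e T_{\pi_v}$. By Lemma 2.5(ii) and Jensen's inequality, the integral of the factor for $v$ against the translate of $\mathfrak n$ is at least $ce^{-C\mathcal L(U_v)}$. It is thus at least a constant $p>0$ when $\mathcal L(U_v)\le2M_1$.

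For $I\subset\Gamma'$ let $E_I$ be the event that all sites of $I$ are empty and at least $k/4$ of them have $\mathcal L(U_v)\le2M_1$. Starting from a configuration in $E_I$, add one loop at each site of an arbitrary subset $I'\subset I$. The original configuration is recovered by deleting all loops of the pieces $j(v)$, $v\in I$. The loops are Poisson processes before the reweighting by $W_+$. Hence the configurations obtained in this way have total $\bM$-weight at least $(1+p)^{k/4}$ times that of $E_I$. This shows
\[
\bM(E_I\,|\,\text{skeleton})\le(1+p)^{-k/4}.
\]

Suppose that (4.7) holds and fewer than $\beta k$ sites of $\Gamma'$ are nonempty, where $\beta\le1/4$. At least $k/2$ sites have load at most $2M_1$, so $E_I$ occurs for the set $I$ of empty sites. Fix $\beta$ so small that
\[
\sum_{i\le\beta k}\binom ki(1+p)^{-k/4}\le e^{-ck}.
\]
Recall that $k\ge cn$. We conclude that, outside a set of $\bM$-measure $Ce^{-cn}$, (4.7) holds and at least $\beta k$ sites of $\Gamma'$ are nonempty.

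\step{Conclusion}

By (4.7), at least $\beta k/2$ of these nonempty sites satisfy $\int_{U_v}\ell_\tau\le\mathcal L(U_v)\le2M_1/\beta$. By Lemmas 2.2 and 3.6(i) they have $\bP_v(H_v^1)\ge y$ for a constant $y>0$. Thus, for every $\xi\in\mathcal E$,
\[
\bM(n_y<cn)\le Ce^{-cn}.
\]
Integrating (4.6) against $\bM$ and using (4.2) proves (4.1).\eop

\noindent\emph{Proof of Corollary 1.2.} The reduction to the two-point function is due to Simon [S73], and we recall it. Let $F=f(\phi(l_1),\dots,\phi(l_k))$, with $f$ bounded and Lipschitz and $l_i\in C_c^\infty(\mathbb R^2)$. If $l$ is a large multiple of $\sum_i|l_i|$, then both $\phi(l)+F$ and $\phi(l)-F$ are increasing. For two such functions, (I4) gives
\[
|\mathrm{Cov}(F,F')|\le\mathrm{Cov}(\phi(l),\phi(l')),
\]
and this passes to $\nu^\pm$.

Those $F$ whose test functions are supported in $\{x_1>0\}$ give a dense set of vectors $\hat F$ in the Osterwalder--Schrader space. Let $H$ be the Hamiltonian and $\hat 1$ the vacuum. By Theorem 1.1,
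\[
(\hat F,e^{-rH}\hat F)-|(\hat1,\hat F)|^2\le C_Fe^{-m_0r}\qquad\text{for all }r\ge0 .
\]
The spectral theorem gives the result.\eop

\noindent\emph{Proof of Theorem 1.4.} We work with one layer on the lattice torus, in zero field. Let $\mathcal V$ be a largest square of sites $v$ with $U_v$ inside a fundamental domain. Its side $m$ is comparable with $N$. We apply Lemma 2.3 with the events $A_v$, and with $H_v^1=H_v^2$ the translate of the event in Lemma 3.6(iii). Let $\eta>0$ be small.

\textbf{Step 1} We prove that with probability at least $1-e^{-c_\eta N}$ there is a cluster $\sC$ with the following two properties:
\begin{itemize}
\item[(a)] its total mass is at least $c_0N^2$, where $c_0>0$ does not depend on $\eta$;
\item[(b)] the components of its complement with diameter greater than $N^{1/3}$ have total area at most $C\eta N^2$.
\end{itemize}

Let $r=\lceil m^{1/4}\rceil$, and tile the part of $\mathcal V$ at distance at least $10r$ from its boundary by squares of side $r$. Call a square \emph{clean} if there is no path of bad sites with diameter $r/4$ or more within distance $5r$ of it. A clean square is surrounded by a $*$-circuit of good sites at a distance between $r$ and $3r/2$, and the circuits of adjacent clean squares are $*$-connected.

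A square is unclean with probability at most $e^{-cr}$, and these events have bounded range of dependence on the grid of squares. Since $r\gg\log m$, a union bound shows that fewer than $\eta m/r$ squares are unclean, except with probability $e^{-c\eta m}$. In that case the entirely clean rows and columns form a connected family which contains all but a fraction $\eta$ of the squares. Their circuits belong to one $*$-connected set $\mathcal C$ of good sites. The open circuits of the $A_v$, $v\in\mathcal C$, belong to one cluster $\sC$, which satisfies (b).

A site of this family of squares belongs to $\mathcal C$ if it is joined by a $*$-path of good sites to distance $5r$. This event has probability at least $3/4$ and range of dependence $10r$. By Hoeffding's inequality, $|\mathcal C|\ge m^2/4$ except with probability $Ce^{-cm^2/r^2}$. Now (a) follows from Lemmas 2.3(ii) and 3.6(iii).

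\textbf{Step 2} Condition on a given set $\sC$ being a cluster, together with its moduli, and suppose that it satisfies (a) and (b). The fields on the components of the complement are then independent and symmetric, and independent of the sign of $\sC$. Each has the Dirichlet law, multiplied by decreasing functions of $|\phi_x|$ at the boundary sites. In the random cluster representation, $e^{\phi(S)/N}$ has conditional mean $\prod_{\sC'}\cosh(|\sC'|_S/N)$, which is increasing. By Lemma 2.2 its expectation is at most that under the Dirichlet law.

For the components of diameter at most $N^{1/3}$ we use (I3) and Lemma 2.1. Together they contribute at most $\exp(CN^{-2}N^{2+2/3})$. For the union $S$ of the other components we use $\log\la e^{\phi(S)/N}\ra\le N^{-1}\la\phi(S)\ra_{g=1/N}\le C\eta N$. By Chebyshev's inequality, the conditional probability of $|\phi(\mathbb T^2_N)|<c_0N^2/2$ is at most
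\[
\exp\big(-c_0N/2+CN^{2/3}+C\eta N\big).
\]
The expected number of clusters satisfying (a) is at most $\la\phi(\mathbb T^2_N)^2\ra/(c_0N^2)^2\le C$. We fix $\eta$ small, sum over $\sC$ and use Step 1. Letting $\e\to0$ proves the first assertion.

\textbf{Step 3} The dynamics (1.1) is reversible for $\nu^N$, with Dirichlet form $\int\|DF\|_{L^2}^2d\nu^N$ [AR91, RZZ15]. Take $F=\psi(N^{-2}\phi(\mathbb T^2_N))$, where $\psi$ is smooth, odd and equal to $1$ on $[c/2,\infty)$, with $c$ from the first assertion. The variance of $F$ is at least $1/2$, and its Dirichlet form is at most $CN^{-2}e^{-cN}$. This proves the bound on the spectral gap.\eop

\begin{thebibliography}{GKPPS26}
\bibitem[AG91]{AG91} M. Aizenman, G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, J. Stat. Phys. 63, 817--835 (1991)
\bibitem[Ai82]{Ai82} M. Aizenman, Geometric analysis of $\phi^4$ fields and Ising models, Comm. Math. Phys. 86, 1--48 (1982)
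\bibitem[AKR97]{AKR97} S. Albeverio, Y. G. Kondratiev, M. R\"ockner, Ergodicity for the stochastic dynamics of quasi-invariant measures with applications to Gibbs states, J. Funct. Anal. 149, 415--469 (1997)
\bibitem[AR91]{AR91} S. Albeverio, M. R\"ockner, Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Related Fields 89, 347--386 (1991)
\bibitem[BD24]{BD24} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77, 2579--2612 (2024)
\bibitem[BDW25]{BDW25} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606
\bibitem[BFS82]{BFS82} D. Brydges, J. Fr\"ohlich, T. Spencer, The random walk representation of classical spin systems and correlation inequalities, Comm. Math. Phys. 83, 123--150 (1982)
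\bibitem[BFS83]{BFS83} D. Brydges, J. Fr\"ohlich, A. Sokal, The random-walk representation of classical spin systems and correlation inequalities II, Comm. Math. Phys. 91, 117--139 (1983)
\bibitem[CGW22]{CGW22} A. Chandra, T. S. Gunaratnam, H. Weber, Phase transitions for $\phi^4_3$, Comm. Math. Phys. 392, 691--782 (2022)
\bibitem[DD03]{DD03} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. 31, 1900--1916 (2003)
\bibitem[DG26]{DG26} P. Duch, M. Gubinelli, Mass gap for the fractional $\Phi^4_2$ model, arXiv:2611.17119
\bibitem[DGR20]{DGR20} H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, Comm. Math. Phys. 374, 891--921 (2020)
\bibitem[DHYZ25]{DHYZ25} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776
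\bibitem[FS77]{FS77} J. Fr\"ohlich, B. Simon, Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality, Ann. Math. 105, 493--526 (1977)
\bibitem[GJS74]{GJS74} J. Glimm, A. Jaffe, T. Spencer, The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model, Ann. Math. 100, 585--632 (1974)
\bibitem[GJS75]{GJS75} J. Glimm, A. Jaffe, T. Spencer, Phase transitions for $\phi^4_2$ quantum fields, Comm. Math. Phys. 45, 203--216 (1975)
\bibitem[GJS76]{GJS76} J. Glimm, A. Jaffe, T. Spencer, A convergent expansion about mean field theory I, II, Ann. Physics 101, 610--669 (1976)
\bibitem[GKPPS26]{GKPPS26} T. S. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis, F. Severo, Supercritical sharpness for the random cluster representation of real-valued spin models, arXiv:2608.18045
\bibitem[GlJ86]{GlJ86} J. Glimm, A. Jaffe, Quantum physics: a functional integral point of view, second edition, Springer, New York
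\bibitem[GPPS25]{GPPS25} T. S. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, The supercritical phase of the $\varphi^4$ model is well behaved, arXiv:2501.05353
\bibitem[Gr06]{Gr06} G. Grimmett, The random-cluster model, Springer, Berlin (2006)
\bibitem[GRS75]{GRS75} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, Ann. Math. 101, 111--259 (1975)
\bibitem[GRS75a]{GRS75a} F. Guerra, L. Rosen, B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$ III, Comm. Math. Phys. 41, 19--32 (1975)
\bibitem[GRS76]{GRS76} F. Guerra, L. Rosen, B. Simon, Boundary conditions for the $P(\phi)_2$ Euclidean field theory, Ann. Inst. H. Poincar\'e A 25, 231--334 (1976)
\bibitem[Ke63]{Ke63} H. Kesten, On the number of self-avoiding walks, J. Math. Phys. 4, 960--969 (1963)
\bibitem[Le77]{Le77} J. L. Lebowitz, Coexistence of phases in Ising ferromagnets, J. Stat. Phys. 16, 463--476 (1977)
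\bibitem[LJ11]{LJ11} Y. Le Jan, Markov paths, loops and fields, Lecture Notes in Mathematics 2026, Springer (2011)
\bibitem[LP81]{LP81} J. L. Lebowitz, C.-E. Pfister, Surface tension and phase coexistence, Phys. Rev. Lett. 46, 1031--1033 (1981)
\bibitem[LSS97]{LSS97} T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by product measures, Ann. Probab. 25, 71--95 (1997)
\bibitem[MR76]{MR76} O. McBryan, J. Rosen, Existence of the critical point in $\phi^4$ field theory, Comm. Math. Phys. 51, 97--105 (1976)
\bibitem[MW15]{MW15} J.-C. Mourrat, H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, Ann. Probab. 45, 2398--2476 (2017)
\bibitem[Ne75]{Ne75} C. M. Newman, Gaussian correlation inequalities for ferromagnets, Z. Wahrsch. Verw. Gebiete 33, 75--93 (1975)
\bibitem[PW81]{PW81} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24, 483--496 (1981)
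\bibitem[RZZ15]{RZZ15} M. R\"ockner, R. Zhu, X. Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, arXiv:1511.08030
\bibitem[RZZ16]{RZZ16} M. R\"ockner, R. Zhu, X. Zhu, Ergodicity for the stochastic quantization problems on the 2D-torus, Comm. Math. Phys. 352, 1061--1090 (2017)
\bibitem[S73]{S73} B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$ I, Comm. Math. Phys. 31, 127--136 (1973)
\bibitem[SG73]{SG73} B. Simon, R. B. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. 33, 145--164 (1973)
\bibitem[Ti13]{Ti13} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141, 475--480 (2013)
\bibitem[TW18]{TW18} P. Tsatsoulis, H. Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, Ann. Inst. H. Poincar\'e Probab. Statist. 54, 1204--1249 (2018)
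\end{thebibliography}

\end{document}
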